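\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}

\title[Stable $2$-systoles in dimension four]{Positive scalar curvature and large stable $2$-systoles in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\stsys}{stsys}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\begin{abstract}
	We prove that the stable $2$-systole of closed, simply connected, spin $4$-manifolds with scalar curvature at least $1$ has no universal upper bound.
	More precisely, for any $L$, every sufficiently long connected sum of copies of $S^2 \times S^2$ carries such a metric with stable $2$-systole at least $L$.
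\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{section: introduction}

The stable norm $\|x\|_g$ of a class $x \in H_2(X;\Z)$ on a closed Riemannian manifold $(X,g)$ is the infimum of the areas of the real cycles that represent $x$.
When $b_2(X)$ is positive, the stable $2$-systole is
\[
	\stsys_2(X,g) := \min \{ \|x\|_g \mid x \in H_2(X;\Z) \text{ is not torsion} \}.
\]
An upper bound for it is a weak way of saying that $X$ contains a small essential surface, since it only asks that some multiple of some class be carried by little area per copy.
Positive scalar curvature is expected to make a manifold small in two directions~\cite{GromovLectures}, and this paper is concerned with how far that principle controls the stable $2$-systole of a $4$-manifold.

Many upper bounds are known for metrics whose scalar curvature satisfies $R_g \ge 1$.
Bray, Brendle, and Neves~\cite{BBN} and Stern~\cite{Stern} established the sharp bound $8\pi$ for the spherical and the homological $2$-systoles of $3$-manifolds.
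Zhu~\cite{Zhu} treated $S^2 \times T^n$ up to dimension seven, and Richard~\cite{Richard} sufficiently stretched metrics on $S^2 \times S^2$.
Sha~\cite{Sha} obtained the bound $24\pi$ for all K\"ahler surfaces, and Tsiamis~\cite{Tsiamis} extended it to higher dimensions.
Following ideas of Gromov~\cite{GromovLectures}, Orikasa~\cite{Orikasa} and Stryker~\cite{Stryker} estimated stable systoles with twisted Dirac operators; the estimate of Stryker applies to every spin $4$-manifold with $b_2 > 0$, and its constant depends on $b_2$.
Cecchini, Hirsch, and Zeidler~\cite{CHZ} found the sharp constant for $\CP^n$, and noted that the case of $\CP^2$ also follows from LeBrun's work on the perturbed Seiberg-Witten equations~\cite{LeBrun}.
Kumar~\cite{Kumar} pointed out that
\begin{equation} \label{ineq: upper}
	\stsys_2(X,g) \le C \, b_2(X) \big( 1 + \log b_2(X) \big)
\end{equation}
for every closed oriented $4$-manifold with $b_2(X) > 0$ and $R_g \ge 1$.

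The bounds for $3$-manifolds and for K\"ahler surfaces do not involve the topology, and these works leave open whether the same is true of Riemannian $4$-manifolds.
We show that it is not.
If $\#^k (S^2 \times S^2)$ denotes the connected sum of $k$ copies of $S^2 \times S^2$, then our main result (Theorem~\ref{thm: main}) reads
\[
	\lim_{k \to \infty} \ \sup \big\{ \stsys_2 \big( \#^k (S^2 \times S^2), g \big) \mid R_g \ge 1 \big\} = \infty.
\]
The metrics are obtained in Section~\ref{section: sums} by surgery on circle bundles over connected sums of copies of $S^1 \times S^2$.
On the bundles themselves, which are constructed in Section~\ref{section: bundles}, the sectional curvature is also uniformly bounded (Theorem~\ref{thm: bundles}).
The use of a twisted circle direction, together with closed forms to bound areas from below, goes back to the examples of systolic freedom of Gromov~\cite{GromovSystoles} and of Babenko and Katz~\cite{BabenkoKatz}.
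The new ingredient is an iterated perturbation of the Euler class (Proposition~\ref{prop: key}).

The effect of such a perturbation can be seen on a single building block.
Let $Y$ be the $3$-sphere with three open balls removed, with boundary spheres $S_1$, $S_2$, $S_3$ and a fixed metric of scalar curvature at least $2$.
A circle bundle over $Y$ is determined by its Euler numbers $(e_1,e_2,e_3)$ on these spheres, whose sum is zero, and the class $n_1 [S_1] + n_2 [S_2]$ lifts to the total space if and only if
\[
	n_1 e_1 + n_2 e_2 = 0.
\]
For the Euler numbers $(1,1,-2)$, the class $[S_1] - [S_2]$ lifts.
For $(Q, Q+1, -2Q-1)$, only the multiples of $(Q+1)[S_1] - Q[S_2]$ do, and so the area of any real cycle that represents a non-torsion integral class is at least a constant multiple of $Q$.
Nevertheless, the scalar curvature stays above $1$ if the length of the fibres is a small multiple of $1/Q$.
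The difficulty lies in assembling blocks into a closed manifold.
The class $[S_1] - [S_2]$ still lifts to a surface whose boundary is one short fibre, and two such surfaces in distant blocks can be joined by an annulus of very small area.
We therefore do not try to remove the small cycles at one stroke.
We choose the perturbation so that none of them closes up without a partner.
This raises the minimal area by a definite factor, and the procedure can be repeated.

Throughout the paper, the norm of a $2$-form is given by $|\omega|^2 = \sum_{a<b} \omega_{ab}^2$ in an orthonormal frame, and $\|\omega\|_{\infty}$ is its maximum.
The only property of the stable norm that we need is the inequality
\begin{equation} \label{ineq: calibration}
	\langle \omega, x \rangle \le \|\omega\|_{\infty} \|x\|_g
\end{equation}
for closed $2$-forms $\omega$.

\section{Circle bundles with large stable systole} \label{section: bundles}
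In this section we construct circle bundles of positive scalar curvature whose stable $2$-systoles are arbitrarily large.
Their bases are modelled on trivalent graphs, and their Euler classes are integral flows on these graphs.
The first three subsections are purely combinatorial, and the last one converts the outcome into geometry.

\subsection{Flows and their lattices} \label{section: flows}
Let $\Theta$ be the graph with one black vertex, one white vertex, and three edges between them, which are coloured $1$, $2$, and $3$.
By a \emph{graph} we always mean a connected covering $\Gamma$ of $\Theta$, with the induced colours.
For a function $e$ on the edges of $\Gamma$ and a vertex $v$, we write $e_{v,i}$ for the value of $e$ on the edge of colour $i$ at $v$, and set $e_v := (e_{v,1}, e_{v,2}, e_{v,3})$.
Let
\[
	A := \{ a \in \Z^3 \mid a_1 + a_2 + a_3 = 0 \}.
\]
We call $e$ a \emph{flow} if $e_v \in A$ for every $v$.
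A flow is \emph{admissible} if every $e_v$ is a primitive vector and $\sup |e| < 3 \inf |e|$.
An admissible flow is bounded and nowhere zero, and we write $E := \max |e|$.

Let $e$ be an admissible flow.
For a vertex $v$ and $a \in A$, we set
\[
	z_v(a) := \frac{a_1}{e_{v,1}} - \frac{a_2}{e_{v,2}}.
\]
Since $e_v$ is primitive, the kernel of $z_v$ is $\Z e_v$.
Moreover,
\begin{equation} \label{ineq: gap}
	z_v(a) = 0 \quad \text{or} \quad |z_v(a)| \ge E^{-2}.
\end{equation}
The number $|a_i e_{v,j} - a_j e_{v,i}|$ is the same for all pairs $i \ne j$, and hence
\begin{equation} \label{ineq: colours}
	\frac{1}{3} |z_v(a)| \le \left| \frac{a_i}{e_{v,i}} - \frac{a_j}{e_{v,j}} \right| \le 3 |z_v(a)| \qquad (i \ne j).
\end{equation}

\begin{defn} \label{defn: lattice}
	The group $\Lambda(\Gamma,e)$ consists of the finitely supported families $w = (w_v)$, where $v$ runs over the vertices and $w_v \in A / \Z e_v$, such that
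	\begin{equation} \label{eq: matching}
		w_{u,i} + w_{v,i} \equiv 0 \pmod{e(\epsilon)}
	\end{equation}
	whenever $\epsilon$ is an edge of colour $i$ with ends $u$ and $v$.
	We set
	\[
		\|w\| := \sum_v |z_v(w_v)|, \qquad \mu(\Gamma,e) := \inf \{ \|w\| \mid 0 \ne w \in \Lambda(\Gamma,e) \}.
	\]
\end{defn}

The group is non-trivial, because it contains the family that is supported at one vertex $v$ and has the value $e_{v,1} e_{v,2} (1,-1,0)$ there.
Together with (\ref{ineq: gap}), this shows that $0 < \mu(\Gamma,e) < \infty$.
Two further observations will be used repeatedly.
First, the support of $w$ has at most $E^2 \|w\|$ vertices by (\ref{ineq: gap}).
Second, the restriction of $w$ to a connected component of its support again satisfies (\ref{eq: matching}); in particular,
\begin{equation} \label{eq: connected}
	\text{the support of $w$ is connected if } 0 < \|w\| < 2\mu(\Gamma,e).
\end{equation}

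Let $T$ be the universal covering of $\Theta$, which is a trivalent tree, and $G$ its deck group, which is free of rank two.
Fix a prime $p$.
Since free groups are residually $p$-finite, there are normal subgroups $G = G_0 \supset G_1 \supset \cdots$ of $G$ whose indices are powers of $p$ and whose intersection is trivial.
The girth of $\Gamma_m := T / G_m$ then tends to infinity with $m$.
A flow on $T$ is called \emph{periodic} if it is invariant under some $G_m$; it then descends to $\Gamma_m$ for all large $m$.

\begin{proposition} \label{prop: girth}
	If $e$ is a periodic admissible flow on $T$, then $\mu(\Gamma_m,e) \ge \mu(T,e)$ for all sufficiently large $m$.
\end{proposition}
\begin{proof}
	Take $m$ so large that $e$ descends to $\Gamma_m$ and the girth of $\Gamma_m$ exceeds $E^2 \mu(T,e)$.
	Suppose that a non-zero $w \in \Lambda(\Gamma_m,e)$ satisfies $\|w\| < \mu(T,e)$.
	We may assume that its support $U$ is connected.
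	The number of vertices of $U$ is less than the girth, and so the subgraph spanned by $U$ is a tree.
	It lifts isomorphically to a subtree $\tilde{U}$ of $T$, and an edge with exactly one end in $\tilde{U}$ projects to an edge with exactly one end in $U$.
	The copy of $w$ on $\tilde{U}$ therefore satisfies (\ref{eq: matching}) on $T$.
	Its norm is $\|w\|$, which is absurd.
\end{proof}

\subsection{Relations} \label{section: relations}
We next describe $\Lambda(T,e)$ in a way that allows us to compare different flows.
A \emph{cochain} is a finitely supported real function $n$ on the edges of $T$.
We write $\|n\|_1 := \sum_{\epsilon} |n(\epsilon)|$, and $\langle n, h \rangle := \sum_{\epsilon} n(\epsilon) h(\epsilon)$ for a flow $h$.
Let $\delta_v$ be the cochain that equals $1$ on the three edges at $v$ and $0$ elsewhere.
We write $n \sim n'$ if $n - n'$ is a finite real linear combination of the $\delta_v$; in that case $n$ and $n'$ have the same pairing with every flow.
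A \emph{relation} for a flow $e$ is an integer-valued cochain $n$ with $\langle n, e \rangle = 0$.

Let $T_{v,i}$ be the set of edges of the branch of $T$ at $v$ that begins with the edge of colour $i$, this edge included.
For a cochain $n$ and a flow $h$, we define
\[
	w_{v,i}(n,h) := \sum_{\epsilon \in T_{v,i}} n(\epsilon) h(\epsilon).
\]
Now let $n$ be a relation for an admissible flow $e$, and abbreviate $w_{v,i}(n,e)$ as $w_{v,i}$.
Then $w_v$ belongs to $A$, and it vanishes outside any subtree that contains the support of $n$.
If $\epsilon$ is an edge of colour $i$ with ends $u$ and $v$, then $T_{u,i}$ and $T_{v,i}$ cover all the edges and have only $\epsilon$ in common; hence
\begin{equation} \label{eq: edge}
	w_{u,i} + w_{v,i} = n(\epsilon) e(\epsilon).
\end{equation}
Thus the $w_v$ define an element of $\Lambda(T,e)$, which we denote by $[n]_e$.
Let $n_v$ be the cochain that has the value $w_{v,i} / e_{v,i}$ on the edge of colour $i$ at $v$, for $i = 1,2,3$, and vanishes elsewhere.
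The equality (\ref{eq: edge}) then says that
\begin{equation} \label{eq: decomposition}
	n = \sum_v n_v.
\end{equation}

\begin{proposition} \label{prop: relations}
	Let $e$ be an admissible flow on $T$.
	\begin{enumerate}
		\item A relation $n$ for $e$ satisfies $[n]_e = 0$ if and only if $n \sim 0$.
		\item Every $w \in \Lambda(T,e)$ equals $[n]_e$ for a relation $n$ with $\|n\|_1 \le 4\|w\|$.
	\end{enumerate}
\end{proposition}
\begin{proof}
	If $[n]_e = 0$, then each $n_v$ is a multiple of $\delta_v$, and $n \sim 0$ by (\ref{eq: decomposition}).
	Conversely, $w_v(\delta_u, e)$ is $e_v$ for $u = v$ and zero for $u \ne v$.
	If $n \sim 0$, then every $w_v(n,e)$ is thus proportional to $e_v$, and $[n]_e = 0$.
	This proves (1).

	Given $w \in \Lambda(T,e)$, we choose representatives $w_v \in A$ that vanish off the support, and define $n$ by (\ref{eq: edge}).
	It is integer-valued by (\ref{eq: matching}).
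	When (\ref{eq: edge}) is summed over $T_{v,i}$, the three terms at each vertex other than $v$ cancel, and we get $w_{v,i}(n,e) = w_{v,i}$.
	Hence $n$ is a relation and $[n]_e = w$.
	By (\ref{eq: decomposition}) and (\ref{ineq: colours}), the real cochain
	\[
		\nu := \sum_v \left( n_v - \frac{w_{v,2}}{e_{v,2}} \delta_v \right)
	\]
	satisfies $\nu \sim n$ and $\|\nu\|_1 \le 4\|w\|$.

	It remains to make $\nu$ integral, which is done by the usual rounding at a random threshold.
	Since $\nu \sim n$, there is a finitely supported real function $\psi$ on the vertices such that $n(\epsilon) - \nu(\epsilon) = \psi(u) - \psi(v)$ for each edge $\epsilon$ with black end $u$ and white end $v$.
	For $s \in [0,1)$, we set
	\[
		n^s(\epsilon) := n(\epsilon) - \lfloor \psi(u) + s \rfloor + \lfloor \psi(v) + s \rfloor
		= \lfloor \psi(u) + \nu(\epsilon) + s \rfloor - \lfloor \psi(u) + s \rfloor.
	\]
	The first expression shows that $n^s$ is an integer-valued cochain with $n^s \sim n$; it is therefore a relation, and $[n^s]_e = w$ by (1).
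	The second gives $\int_0^1 |n^s(\epsilon)| \,ds = |\nu(\epsilon)|$.
	Consequently $\|n^s\|_1 \le \|\nu\|_1$ for some $s$.
\end{proof}

\subsection{Perturbations of flows} \label{section: perturbations}
We first find a direction in which all the small relations with connected support are broken at once.

\begin{proposition} \label{prop: direction}
	Let $e$ be a periodic admissible flow on $T$, and $L > 0$.
	There is a periodic flow $h$ with the following properties.
	\begin{enumerate}
		\item The integer $d_v := h_{v,1} e_{v,2} - h_{v,2} e_{v,1}$ is non-zero for every vertex $v$.
		\item If $n$ is a relation for $e$ such that $[n]_e$ has connected support and $0 < \|[n]_e\| \le L$, then $\langle n, h \rangle \ne 0$.
	\end{enumerate}
\end{proposition}
\begin{proof}
	A \emph{line} is a bi-infinite path $\lambda$ in $T$ whose edges alternate between two colours $i < j$.
	Let $\phi_{\lambda}$ be the flow that equals $1$ on the edges of $\lambda$ of colour $i$, equals $-1$ on those of colour $j$, and vanishes off $\lambda$.
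	Exactly three lines pass through each vertex.

	We claim that, for large $m$, two distinct lines that meet a common connected set of at most $E^2 L$ vertices lie in different $G_m$-orbits.
	Up to the action of $G$ there are finitely many such pairs $(\lambda, \lambda')$, and $G_m$ is normal; it thus suffices to treat one pair.
	We may assume that $\lambda' = \gamma \lambda$ with $\gamma \in G$.
	The line $\lambda$ covers an embedded loop in $\Theta$, and so its stabiliser is generated by a member $a$ of a free basis of $G$.
	Since $\gamma \notin \langle a \rangle$, the commutator $[\gamma, a]$ is non-trivial.
	If $\lambda' \in G_m \lambda$, then $\gamma \in G_m \langle a \rangle$ and hence $[\gamma,a] \in G_m$, which fails for large $m$.
	This proves the claim.

	Fix such an $m$.
	We number the finitely many $G_m$-orbits of lines by distinct positive integers, and write $r(\lambda)$ for the number of the orbit of $\lambda$.
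	Take an integer $B > \max(3L, E)$, and define a periodic flow by the locally finite sum
	\[
		h := \sum_{\lambda} B^{r(\lambda)} \phi_{\lambda}.
	\]
	We will use the fact that a sum $\sum_r c_r B^r$ with integers $|c_r| < B$ vanishes only if every $c_r$ does.

	The three lines $\lambda_{12}$, $\lambda_{13}$, and $\lambda_{23}$ through $v$ have different pairs of colours, and hence lie in different orbits.
	We have
	\[
		d_v = - e_{v,3} B^{r(\lambda_{12})} + e_{v,2} B^{r(\lambda_{13})} - e_{v,1} B^{r(\lambda_{23})},
	\]
	and (1) follows.

	Let $n$ be as in (2), and $U$ the support of $w := [n]_e$.
	For a line $\lambda$ of colours $i < j$, the equality (\ref{eq: decomposition}) gives
	\[
		c_{\lambda} := \langle n, \phi_{\lambda} \rangle = \sum_{v \in \lambda \cap U} \left( \frac{w_{v,i}}{e_{v,i}} - \frac{w_{v,j}}{e_{v,j}} \right).
	\]
	This number is an integer, it vanishes unless $\lambda$ meets $U$, and $|c_{\lambda}| \le 3L$ by (\ref{ineq: colours}).
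	The finite tree $U$ has a vertex $v$ with at most one neighbour in $U$.
	One of the lines through $v$ then meets $U$ in $v$ alone, and $c_{\lambda} \ne 0$ for this line by (\ref{ineq: colours}).
	Finally, $U$ has at most $E^2 L$ vertices, so that the lines meeting $U$ have distinct numbers $r(\lambda)$.
	We conclude that $\langle n, h \rangle = \sum_{\lambda} c_{\lambda} B^{r(\lambda)} \ne 0$.
\end{proof}

The next proposition is the heart of the construction.

\begin{proposition} \label{prop: key}
	For every periodic admissible flow $e$ on $T$, there is a periodic admissible flow $e'$ with
	\[
		\mu(T,e') \ge \frac{3}{2} \mu(T,e).
	\]
\end{proposition}
\begin{proof}
	We abbreviate $\mu(T,e)$ as $\mu$.
	Let $h$ be given by Proposition~\ref{prop: direction} for $L = 2\mu$, and set $H := \max |h|$.
	The non-zero integers $d_v$ take finitely many values, and we let $P$ be a positive common multiple of them.
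	We define
	\[
		e' := Qe + Ph,
	\]
	where $Q$ is a positive integer coprime to $P$.
	We take $Q$ so large that $\sup |e'| < 3 \inf |e'|$ and that $t := P/Q$ satisfies
	\begin{equation} \label{ineq: t}
		tH \le \frac{1}{2}, \qquad 48 \mu E H t \le \frac{1}{4E^2}.
	\end{equation}
	A prime that divides $e'_v$ also divides $e'_{v,1} e_{v,2} - e'_{v,2} e_{v,1} = P d_v$.
	It then divides $P$, and therefore $Q e_v$, which is impossible.
	Thus $e'$ is periodic and admissible.

	Suppose that a non-zero $w' \in \Lambda(T,e')$ satisfies $\|w'\| < 3\mu/2$.
	By Proposition~\ref{prop: relations}~(2), we have $w' = [n]_{e'}$ for a relation $n$ for $e'$ with $\|n\|_1 \le 6\mu$.
	The integer $\langle n, e \rangle = -t \langle n, h \rangle$ has absolute value at most $6 \mu H t < 1$, and so
	\begin{equation} \label{eq: both}
		\langle n, e \rangle = \langle n, h \rangle = 0.
	\end{equation}
	In particular, $n$ is also a relation for $e$.
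	The condition $n \sim 0$ does not refer to any flow; hence Proposition~\ref{prop: relations}~(1) shows that $w := [n]_e$ is non-zero.

	We now compare $\|w\|$ with $\|w'\|$.
	Fix $v$ and $i$, and set $x := w_{v,i}(n,e)$ and $y := w_{v,i}(n,h)$, so that $|x| \le 6\mu E$ and $|y| \le 6\mu H$.
	Since $|e_{v,i}| \ge 1$ and $tH \le 1/2$, we have
	\[
		\left| \frac{w_{v,i}(n,e')}{e'_{v,i}} - \frac{w_{v,i}(n,e)}{e_{v,i}} \right|
		= \frac{t \, |y e_{v,i} - x h_{v,i}|}{|e_{v,i}| \, |e_{v,i} + t h_{v,i}|}
		\le 24 \mu E H t.
	\]
	Write $z'_v$ for the function $z_v$ that belongs to $e'$.
	By (\ref{ineq: t}), the numbers $z'_v(w'_v)$ and $z_v(w_v)$ differ by at most $1/(4E^2)$.
	In view of (\ref{ineq: gap}), this yields
	\[
		|z'_v(w'_v)| \ge \frac{3}{4} |z_v(w_v)|
	\]
	at every vertex, and therefore $\|w\| \le \frac{4}{3} \|w'\| < 2\mu$.
	The support of $w$ is connected by (\ref{eq: connected}).
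	Proposition~\ref{prop: direction}~(2) now gives $\langle n, h \rangle \ne 0$, which contradicts (\ref{eq: both}).
\end{proof}

\begin{corollary} \label{cor: flows}
	For any $L > 0$ and any prime $p$, there are a power $k$ of $p$, a graph $\Gamma$ with $2k$ vertices, and an admissible flow $e$ on $\Gamma$ such that $\mu(\Gamma,e) \ge L$.
\end{corollary}
\begin{proof}
	The flow on $T$ with $e_v = (1,1,-2)$ for all $v$ is periodic and admissible.
	Starting from it, we apply Proposition~\ref{prop: key} until $\mu(T,e) \ge L$, and then Proposition~\ref{prop: girth}.
\end{proof}

\subsection{Metrics and closed forms} \label{section: metrics}
In this subsection we associate a Riemannian $4$-manifold with an admissible flow on a finite graph, and bound its stable $2$-systole from below in terms of $\mu$.

The following data are fixed once and for all.
Let $Y$ be the $3$-sphere with three open balls removed, and give its boundary spheres $S_1$, $S_2$, $S_3$ the boundary orientation.
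By the construction of Gromov and Lawson~\cite{GromovLawson} and rescaling, $Y$ has a metric of scalar curvature at least $2$ that is a product on disjoint collars $V_i$ of the $S_i$.
Let $\alpha_i$ be the pull-back to $V_i$ of a $2$-form on $S_i$ with integral $1$, and $\chi_i$ a smooth function supported in $V_i$ that equals $1$ near $S_i$.
The image of $H^2(Y;\R)$ in $H^2(\partial Y;\R) = \R^3$ is $A \otimes \R$.
We can therefore choose closed $2$-forms $\beta(a)$ on $Y$, depending linearly on $a \in A \otimes \R$, such that $\beta(a) = a_i \alpha_i$ on $V_i$.
The letters $c$, $C_1$, and $C_2$ will denote positive constants that depend only on these data.

Let $\Gamma$ be a graph with $2k$ vertices, and $e$ an admissible flow on it.
We take a copy $Y_v$ of $Y$ for each vertex $v$, and for each edge of colour $i$ we glue the copies of $S_i$ at its two ends by the identity map.
The result is a Riemannian covering $(N,g_N)$ of the double of $Y$.
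Since $b_1(\Gamma) = k+1$, the manifold $N$ is diffeomorphic to $\#^{k+1} (S^1 \times S^2)$, and the gluing spheres generate $H_2(N;\Z)$.
The forms $\beta(e_v)$ on the blocks $Y_v$ fit together to a smooth closed $2$-form $F$ on $N$.
Its class is integral, and it is primitive because $e_v$ is.

Let $\pi \colon M \to N$ be a principal $\R/\Z$-bundle with a connection form $\theta$ such that $d\theta = \pi^* F$, where $\theta$ has integral $1$ over each fibre.
We equip $M$ with the metric
\[
	g := \pi^* g_N + \ell^2 \, \theta \otimes \theta, \qquad \ell := \frac{c}{E}.
\]
By O'Neill's formulae~\cite[Chapter 9]{Besse}, the curvature tensor of $g$ is a universal linear expression in the curvature tensor of $g_N$, in $\ell^2 F \otimes F$, and in $\ell \nabla F$, and
\[
	R_g = R_{g_N} - \frac{1}{2} \ell^2 |F|^2.
\]
Both $|F|/E$ and $|\nabla F|/E$ are bounded in terms of the fixed data.
We can thus choose $c$ so that
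\begin{equation} \label{ineq: curvature}
	R_g \ge 1, \qquad |\mathrm{sec}_g| \le C_1
\end{equation}
for all $\Gamma$ and $e$.

For each vertex $v$, we define a function on $Y_v$ and a closed $2$-form on $M_v := \pi^{-1}(Y_v)$ by
\[
	f_v := \frac{\chi_1}{e_{v,1}} - \frac{\chi_2}{e_{v,2}}, \qquad
	\omega_v := \pi^* \beta(1,-1,0) - d \big( (\pi^* f_v) \, \theta \big).
\]
Near $S_i$, the function $f_v$ is constant and $f_v F = \beta(1,-1,0)$.
Hence $\omega_v$ vanishes near $\partial M_v$, and it extends by zero to a closed form on $M$.
Admissibility gives $|e_{v,i}| > E/3$, so that $E |f_v|$ and $E |df_v|$ are bounded in terms of the fixed data.
Since $|\theta| = E/c$, we obtain
\begin{equation} \label{ineq: omega}
	|\omega_v| \le |\beta(1,-1,0)| + |df_v| \, |\theta| + |f_v| \, |F| \le C_2.
\end{equation}

\begin{proposition} \label{prop: periods}
	We have $b_2(M) = 2k$.
	For every non-torsion class $x \in H_2(M;\Z)$, there is a non-zero $w \in \Lambda(\Gamma,e)$ such that $\langle \omega_v, x \rangle = z_v(w_v)$ for all $v$.
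\end{proposition}
\begin{proof}
	The part $M_{\epsilon}$ of $M$ over the gluing sphere of an edge $\epsilon$ is a circle bundle over $S^2$ with non-zero Euler number.
	It is thus a rational homology sphere, and $H_1(M_{\epsilon};\Z)$ is generated by a fibre $\gamma_{\epsilon}$.
	The Mayer-Vietoris sequence for the black and the white blocks gives
	\[
		H_2(M;\R) = \bigoplus_v H_2(M_v;\R).
	\]
	Since $H_1(Y) = 0$, the Gysin sequence shows that $\pi_*$ identifies $H_2(M_v;\R)$ with the kernel of $F$ in $H_2(Y;\R)$.
	This kernel is the line spanned by $e_{v,2}[S_1] - e_{v,1}[S_2]$, and $\omega_v$ takes the value $e_{v,1} + e_{v,2} \ne 0$ on the corresponding generator.
	Hence $b_2(M) = 2k$, and the classes of the $\omega_v$ form a basis of $H^2(M;\R)$.

	We represent $x$ by a smooth integral cycle transverse to the $M_{\epsilon}$, and cut it into integral chains $x_v$ in $M_v$.
	If $\epsilon$ has ends $u$ and $v$, the parts of $\partial x_u$ and $\partial x_v$ in $M_{\epsilon}$ are opposite $1$-cycles.
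	We add a suitable chain in $M_{\epsilon}$ to $x_u$ and subtract it from $x_v$, so that these cycles become multiples of $\gamma_{\epsilon}$.
	Let $r_{v,i}$ be the multiplicity in $\partial x_v$ of the fibre over $S_i$; then $r_{u,i} = -r_{v,i}$ for every edge of colour $i$ with ends $u$ and $v$.

	The boundary of the projection of $x_v$ is supported on three points.
	The projection therefore defines a class $\sum_i n_{v,i} [S_i]$ in $H_2(Y;\Z)$, where the $n_{v,i}$ are integers, and
	\[
		\int_{x_v} \pi^* \beta(a) = \sum_i n_{v,i} a_i
	\]
	for all $a \in A$.
	For $a = e_v$ the integrand is $d\theta$, and Stokes' theorem gives $\sum_i n_{v,i} e_{v,i} = \sum_i r_{v,i}$.
	The integers
	\[
		w_{v,i} := n_{v,i} e_{v,i} - r_{v,i}
	\]
	thus form vectors $w_v \in A$, and they satisfy (\ref{eq: matching}).
	A second use of Stokes' theorem yields
	\[
		\langle \omega_v, x \rangle = \int_{x_v} \omega_v = n_{v,1} - n_{v,2} - \frac{r_{v,1}}{e_{v,1}} + \frac{r_{v,2}}{e_{v,2}} = z_v(w_v).
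	\]
	These numbers are not all zero, because $x$ is not torsion and the $\omega_v$ span $H^2(M;\R)$.
\end{proof}

\begin{theorem} \label{thm: bundles}
	There is a constant $C_1$ with the following property.
	For any $L > 0$ and any prime $p$, there are a power $k$ of $p$, a principal circle bundle $M$ over $\#^{k+1}(S^1 \times S^2)$ with primitive Euler class and $b_2(M) = 2k$, and a metric $g$ on $M$ such that
	\[
		R_g \ge 1, \qquad |\mathrm{sec}_g| \le C_1, \qquad \stsys_2(M,g) \ge L.
	\]
	In fact, for every non-torsion $x \in H_2(M;\Z)$, there is a smooth closed $2$-form $\omega$ with $\|\omega\|_{\infty} \le 1$ and $\langle \omega, x \rangle \ge L$.
\end{theorem}
\begin{proof}
	Corollary~\ref{cor: flows} provides $\Gamma$ and $e$ with $\mu(\Gamma,e) \ge C_2 L$.
	The associated manifold $(M,g)$ satisfies (\ref{ineq: curvature}).
	Given $x$, we take $w$ as in Proposition~\ref{prop: periods} and set
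	\[
		\omega := \frac{1}{C_2} \sum_v \operatorname{sign} \big( z_v(w_v) \big) \, \omega_v.
	\]
	The summands have disjoint supports, and hence $\|\omega\|_{\infty} \le 1$ by (\ref{ineq: omega}).
	Moreover, $\langle \omega, x \rangle = \|w\| / C_2 \ge L$.
	The bound on the stable systole is now a consequence of (\ref{ineq: calibration}).
\end{proof}

\section{Connected sums of $S^2 \times S^2$} \label{section: sums}
In this section we kill the fundamental groups of our circle bundles, at the cost of a bounded factor in the stable systole.
We begin by identifying their diffeomorphism types.

\begin{proposition} \label{prop: topology}
	The total space $M$ of a principal circle bundle with primitive Euler class over $N = \#^{k+1}(S^1 \times S^2)$ is diffeomorphic to the connected sum of $k+1$ copies of $S^1 \times S^3$ and $k$ copies of $S^2 \times S^2$.
\end{proposition}
\begin{proof}
	Handle slides realise all elementary automorphisms of $H_1(N;\Z) \cong H^2(N;\Z)$.
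	We may therefore assume that $N$ arises from $S^1 \times S^2$ by removing $2k$ balls and identifying their boundaries in pairs, and that the Euler number is $\pm 1$ on a sphere $\{\mathrm{pt}\} \times S^2$ and zero on the $k$ new spheres.
	We trivialise the bundle over the new spheres, cut along them, and fill in trivial bundles over balls.
	The total space so obtained is $S^1 \times S^3$, in which the fibres are null-homotopic.
	Thus $M$ arises from $S^1 \times S^3$ by removing tubular neighbourhoods of $2k$ null-homotopic circles and identifying their boundaries in pairs, by maps that are linear on the normal spheres.

	Homotopic embeddings of a closed $1$-manifold in a $4$-manifold are isotopic, and the exterior of a circle in $S^4$ is $D^2 \times S^2$.
	The exterior of the $2k$ circles is hence the interior connected sum of $S^1 \times S^3$ and $2k$ copies of $D^2 \times S^2$.
	Each identification joins two of these copies to form an $S^2$-bundle over $S^2$, which is attached to the rest along two necks; it thus contributes this bundle and one copy of $S^1 \times S^3$ as connected summands.
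	Since $TM \cong \pi^* TN \oplus \R$ is trivial, $M$ is spin, and all the $S^2$-bundles are trivial.
\end{proof}

We next show that closed forms can be pushed off points and circles.

\begin{proposition} \label{prop: cutoff}
	Let $(Z,g)$ be a closed, oriented, Riemannian $4$-manifold, and $W \subset Z$ a disjoint union of finitely many points and embedded circles.
	If $\rho > 0$ is sufficiently small, then for every closed $2$-form $\omega$ on $Z$ there is a closed $2$-form $\omega'$ that vanishes on the $\rho$-neighbourhood of $W$, coincides with $\omega$ outside the $2\rho$-neighbourhood, and satisfies $\|\omega'\|_{\infty} \le 6 \|\omega\|_{\infty}$.
\end{proposition}
\begin{proof}
	An orthonormal framing and the normal exponential map identify each component of the $2\rho$-neighbourhood with a flat model $B^4$ or $S^1 \times B^3$, and the bi-Lipschitz constants of these identifications tend to $1$ as $\rho \to 0$.
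	It is therefore enough to obtain the constant $5$ in the flat models.
	Let $r$ be the distance from $W$, and $H_t$ the map that multiplies the normal coordinates by $t \in [0,1]$.
	We have $H_0^* \omega = 0$ because $\dim W \le 1$, and so
	\[
		\eta := \int_0^1 H_t^* \big( \iota_{r \partial_r} \omega \big) \, \frac{dt}{t}
	\]
	is a smooth primitive of $\omega$.
	Since $H_t$ is $1$-Lipschitz, $|\eta| \le r \|\omega\|_{\infty}$.
	Take a function $\chi$ with values in $[0,1]$ and support in $\{r < 2\rho\}$ such that $\chi = 1$ on $\{r \le \rho\}$ and $|d\chi| \le 2/\rho$.
	Then
	\[
		\omega' := \omega - d(\chi \eta) = (1 - \chi) \omega - d\chi \wedge \eta
	\]
	satisfies $|\omega'| \le 5 \|\omega\|_{\infty}$.
\end{proof}

We will use the surgery theorem of Gromov and Lawson~\cite{GromovLawson} in the following form, which keeps track of the lower bound (see~\cite{BarDahl, Hoelzel}).
Let $(Z,g)$ be closed with $R_g \ge 1$, and let $X$ arise from $Z$ by surgeries along disjoint framed spheres of codimension at least three.
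Then, for every sufficiently small $\rho > 0$, there is a metric $g'$ on $X$ with $R_{g'} \ge 1/2$ that coincides with $g$ outside the $\rho$-neighbourhood of the spheres.

\begin{theorem} \label{thm: main}
	For any $L > 0$ there is an integer $k_0$ such that, for every $k \ge k_0$, the manifold $\#^k (S^2 \times S^2)$ carries a smooth Riemannian metric $g$ with
	\[
		R_g \ge 1 \qquad \text{and} \qquad \stsys_2 \big( \#^k (S^2 \times S^2), g \big) \ge L.
	\]
\end{theorem}
\begin{proof}
	We apply Theorem~\ref{thm: bundles} with $12L$ in place of $L$, once for $p = 2$ and once for $p = 3$.
	This gives manifolds $M_2$ and $M_3$ with second Betti numbers $2k_2$ and $2k_3$, where $k_2$ and $k_3$ are coprime.
	Set $k_0 := k_2 k_3$.
	Any $k \ge k_0$ can be written as $a k_2 + b k_3$ with integers $a, b \ge 0$.
	Let $Z$ be the disjoint union of $a$ copies of $M_2$ and $b$ copies of $M_3$.

	We decompose the components of $Z$ as in Proposition~\ref{prop: topology}, and let $K \subset Z$ be the compact union of the $k$ punctured $S^2 \times S^2$ summands.
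	We perform surgery on a circle $S^1 \times \{\mathrm{pt}\}$ in each $S^1 \times S^3$ summand, and join the components by $a + b - 1$ connected sums.
	The set $W$ of circles and points involved is chosen disjoint from $K$.
	The resulting manifold $X$ is diffeomorphic to $\#^k (S^2 \times S^2)$, and the inclusions of $K$ induce isomorphisms
	\[
		H_2(Z;\Z) \cong H_2(K;\Z) \cong H_2(X;\Z) \cong \Z^{2k}.
	\]
	Take $\rho$ so small that Proposition~\ref{prop: cutoff} and the surgery theorem apply and that the $2\rho$-neighbourhood of $W$ misses $K$.
	Let $g'$ be the resulting metric on $X$, for which $R_{g'} \ge 1/2$.

	Let $x \in H_2(K;\Z)$ be non-zero.
	Its part in some component of $Z$ is not torsion.
	Theorem~\ref{thm: bundles} gives a closed $2$-form $\omega$, supported on that component, with $\|\omega\|_{\infty} \le 1$ and $\langle \omega, x \rangle \ge 12L$.
	The form $\omega'$ of Proposition~\ref{prop: cutoff} vanishes wherever the manifold or the metric has been changed, and it coincides with $\omega$ on $K$.
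	It thus extends by zero to a closed form on $(X,g')$ with $\|\omega'\|_{\infty} \le 6$ and $\langle \omega', x \rangle \ge 12L$.
	By (\ref{ineq: calibration}), we have $\|x\|_{g'} \ge 2L$.
	The metric $g := g'/2$ has the required properties.
\end{proof}

Recall that a closed $2m$-manifold is $2$-essential if some product of $m$ real cohomology classes of degree two is non-zero.
Stryker~\cite[Theorem 1.1]{Stryker} bounds the stable $2$-systole of such a manifold, when it is spin and $R_g \ge 1$, in terms of $m$ and $b_2$.
The dependence on $b_2$ cannot be dropped for any $m \ge 2$.

\begin{corollary} \label{cor: higher}
	For any $m \ge 2$ and $L > 0$, there is a closed, simply connected, spin, $2$-essential Riemannian $2m$-manifold with scalar curvature at least $1$ and stable $2$-systole at least $L$.
\end{corollary}
\begin{proof}
	Take the Riemannian product of a manifold given by Theorem~\ref{thm: main} with $m-2$ round $2$-spheres of area $L$.
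	A non-zero class of degree two has non-zero image under the projection to some factor, and the projections do not increase area.
\end{proof}

\begin{remark}
	For $X = \#^k (S^2 \times S^2)$, the group $\pi_2(X) \cong H_2(X;\Z)$ is torsion-free.
	In the metrics of Theorem~\ref{thm: main}, every non-contractible $2$-sphere and every homologically non-trivial oriented surface therefore has area at least $L$.
	Thus the universal bounds of~\cite{BBN, Stern} do not extend to dimension four, and the K\"ahler hypothesis in~\cite{Sha} cannot be removed, whatever constant is allowed.
	We do not determine the order of growth in $k$.
	Each use of Proposition~\ref{prop: key} passes to a much larger covering, and our examples stay far below the upper bound (\ref{ineq: upper}).
\end{remark}

\end{document}
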